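\documentclass[11pt]{article}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\newcommand{\F}{\mathbb{F}_q}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ba}{{\bf a}}
\newcommand{\bb}{{\bf b}}
\newcommand{\be}{{\bf e}}
\newcommand{\E}{{\bf E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Cl}{\operatorname{Cl}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}

\title{\bf On the Solving Degree of Random Polynomial Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The solving degree of a system of equations over $\F$ is the degree that an algebraic algorithm, such as XL or a Gr\"obner basis algorithm, has to reach in order to solve it. For random systems, the accepted estimates of this degree rest on an unproved hypothesis known as semi-regularity. We first construct one system that is semi-regular in a long range of degrees. We then show that one such system forces almost all systems with a constant factor more variables to be semi-regular in the same range. This works over every finite field, including $\FF_2$.

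It follows, with no hypothesis, that for fixed $q$ and $d\ge 2$ a random system of $m$ equations of degree $d$ in $n$ variables, $2n\le m\le n^d$, has solving degree
$$\Theta\left((n^d/m)^{1/(d-1)}\right)$$
with probability $1-2^{-\Omega(n)}$. The same is true when a solution is planted. In particular, a random system of $O(n)$ quadratic equations over $\FF_2$ has no polynomial calculus refutation of degree $o(n)$ or of size $2^{o(n)}$.
\end{abstract}

\section{Introduction}

Let $F_1,\ldots,F_m$ be uniformly random polynomials of degree at most $d$ in $n$ variables over $\F$. We wish to find a common zero in $\F^n$, or to prove that there is none. For $d=2$ this is the MQ problem, whose hardness is the basic assumption of multivariate cryptography, see e.g.\ \cite{BGP06}. The standard attacks, XL \cite{CKPS00} and Gr\"obner basis algorithms \cite{F99}, multiply the equations by monomials and take linear combinations. Their cost is governed by the largest degree they reach. The proof system that captures them is the polynomial calculus \cite{CEI96}.

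Bardet, Faug\`ere and Salvy \cite{BFS03} estimated this degree for \emph{semi-regular} systems, and conjectured that almost all systems over $\FF_2$ are semi-regular. For $m=cn$ quadratic equations their estimate is linear in $n$ \cite{BFSY05}. Whether random systems really need such a degree has remained open. Hodges, Molina and Schlather \cite{HMS17} showed that the conjecture fails when $m$ and the degrees are fixed, which leaves the case $m\ge n$ untouched. The analogous statement for generic coefficients is Fr\"oberg's conjecture \cite{Fr85}. It was proved in degree $d+1$ by Hochster and Laksov \cite{HL87}, and up to degree $2d-1$ for large $n$ by Boij, Dannetun and Lundqvist \cite{BDL26}. There are rigorous \emph{upper} bounds on the solving degree in several settings \cite{ST21,S23,KMOSW26}. Linear \emph{lower} bounds are known for sparse random systems, by Ben-Sasson and Impagliazzo \cite{BI99} and Alekhnovich and Razborov \cite{AR01}. Those proofs use the expansion of the graph joining each equation to its variables, and for a uniformly random system that graph is complete. For uniformly random systems over a fixed finite field, we know of no earlier lower bound on the solving degree that grows with $n$.

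\subsection{Our results}

We determine the solving degree of a random system up to a constant factor. For a function $g:\F^n\to\F$, let $\deg_q(g)$ be the least degree of a polynomial that represents it. A \emph{form} is a homogeneous polynomial.

\begin{dfn}\label{dfn:main}
Let $F=(F_1,\ldots,F_m)$ be polynomials of degree at most $d$, and let $f_j$ be the homogeneous part of degree $d$ of $F_j$. We call $f=(f_1,\ldots,f_m)$ the \emph{top part} of $F$.
\begin{itemize}
\item For $D\ge d$, let $\cV_D(F)$ be the smallest linear space of functions that contains $F_1,\ldots,F_m$, and contains $x_1g,\ldots,x_ng$ whenever it contains a function $g$ with $\deg_q(g)<D$.
\item If $F$ has at most one solution, its \emph{solving degree} is the least $D\ge d$ for which $\cV_D(F)$ contains all affine functions that vanish on the set of solutions.
\item Let $B=\F[x_1,\ldots,x_n]/(x_1^q,\ldots,x_n^q)$. A \emph{syzygy of degree $e$} is a tuple $(g_1,\ldots,g_m)\in B^m$ of forms of degree $e-d$ with $\sum_j g_jf_j=0$ in $B$. It is \emph{trivial} if it is a $B$-linear combination of the tuples $f_i\be_j-f_j\be_i$ and $f_j^{q-1}\be_j$, where the $\be_j$ are the unit vectors.
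\item We call $f$ \emph{semi-regular up to degree $D$} if all its syzygies of degree at most $D$ are trivial.
\end{itemize}
\end{dfn}

Every polynomial that has a polynomial calculus derivation of degree $D$ from $F$ and the field equations $x_i^q-x_i$ represents a function in $\cV_D(F)$. So the solving degree is a lower bound for all the algorithms mentioned above. We prove the following.

\begin{theorem}\label{thm:main}
There is an absolute constant $\epsilon>0$ with the following property. Let $q$ be a prime power, $d\ge2$, $m\ge n$, and let $D$ be an integer with
$$d\le D\le \frac{\epsilon}{d}\cdot\left(\frac{n^d}{m}\right)^{1/(d-1)}.$$
Choose forms $f_1,\ldots,f_m$ of degree $d$ in $n$ variables over $\F$ uniformly and independently. With probability at least $1-2^{-n/10}$,
\begin{itemize}
\item $f$ is semi-regular up to degree $D$, and
\item for every system $F$ with top part $f$, the space $\cV_D(F)$ contains no nonzero function of degree less than $d$.
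\end{itemize}
\end{theorem}

For fixed $q$ and $d$ the range of $D$ is best possible up to a constant factor, by Theorem~\ref{thm:upper} in Section~\ref{sec:upper}. Thus the semi-regularity heuristic predicts the correct order of growth. We do not prove that it predicts the correct constant. Our $\epsilon$ is far too small to say anything about the parameters used in practice, and the exact form of the conjecture of \cite{BFS03} for $m\ge n$ remains open.

\subsection{Finding a planted solution}

In cryptography one picks a secret point and a random system that vanishes at it. This changes only the constant terms, and Theorem~\ref{thm:main} allows arbitrary terms of degree less than $d$. Hence a computation in degree $D$ does not produce even one linear equation satisfied by the secret. The theorem also applies to attacks that first guess the values of, say, $x_1,\ldots,x_{n/2}$. The top part of the remaining system is uniformly random and does not depend on the guess, so the lower bound for $n/2$ variables holds for all guesses at once. The consequences for planted and for unsatisfiable systems are collected in Corollary~\ref{cor:final}.

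\section{Overview of the proof of Theorem \ref{thm:main}}

Our proof shares a criterion with the algorithm of Abasi, Bshouty, Gabizon and Haramaty \cite{ABGH13} for $r$-simple $k$-paths. They call a monomial an \emph{$r$-monomial} if none of its exponents exceeds $r$. Their idea is that a form contains a $(q-1)$-monomial exactly when its degree does not fall once it is viewed as a function on $\F^n$, and that this can be certified on a smaller subspace. The subspace is reached one hyperplane at a time, as in the low-degree test of Haramaty, Shpilka and Sudan \cite{HSS13}. We use the same criterion, and our recursion on the variables resembles this passage through hyperplanes. The difficulty is that \cite{ABGH13} deals with one polynomial, and we deal with all the sums $\sum_j g_jf_j$. Their number is doubly exponential in $n$, while $f$ has only polynomially many random coefficients. A union bound is therefore of no use.

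\paragraph{Finding one good system}
Let $q$ be a power of the prime $p$, and put $r=q/p$. We first build a system with no nontrivial syzygies up to degree $D$, in a ring spanned by the $r$-monomials in $s$ variables. The variables are split into $O(D)$ blocks. Each block carries many forms with no short algebraic relation among them, and the blocks are combined by an expander code. The closure method of Alekhnovich and Razborov \cite{AR01}, applied to the parity checks of the code, breaks every relation of low degree into relations among few blocks. These are harmless because the code has large distance. This is done in Section~\ref{sec:one}.

\paragraph{Passing from one system to almost all}
Over an exponentially large field the Schwartz--Zippel lemma would now finish the proof. Over $\FF_2$ it gives nothing. Instead we follow the \emph{dimension} $h$ of the space of syzygies modulo the trivial ones, and compare it with its value on the hyperplane $x_n=0$. If we keep only the powers of $x_n$ up to $x_n^r$, the comparison is governed by matrices whose entries have degree at most $r$ in the random coefficients. At a random point of $\F^N$ such a matrix loses, in expectation, at most a fraction $r/q\le1/2$ of its rank. With suitable weights on the degrees this gives
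$$\E[h]\ \le\ \E[h\mbox{ with generic coefficients for }x_n]+\frac34\cdot\E[h\mbox{ on }x_n=0].$$
We apply this to each variable in turn. A branch of the recursion that makes $s$ variables generic contributes zero, because it specializes to our good system. Every other branch collects the factor $3/4$ almost $n$ times. So $\E[h]$ is exponentially small once $n\ge100s$. The details are in Section~\ref{sec:hyper}.

\section{Definitions and Preliminary Results}\label{sec:prelim}

Throughout, $q$ is a power of the prime $p$, and $K$ is a field containing $\F$. We write $[k]=\{1,\ldots,k\}$. Graded spaces are finite dimensional and vanish in negative degrees, and $M_e$ is the part of $M$ of degree $e$.

Let $\cR_{\le e}$ be the space of functions $g:\F^n\to\F$ with $\deg_q(g)\le e$. The $(q-1)$-monomials of degree at most $e$ are a basis of it, and replacing $x_i^q$ by $x_i$ lowers the degree of any other monomial. This proves the criterion used in \cite{ABGH13} for prime $q$.

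\begin{lemma}\label{lem:degq}
A form $g$ of degree $e$ has $\deg_q(g)=e$ if and only if it contains a $(q-1)$-monomial, that is, if and only if $g\ne0$ in $B$. Hence $B_e=\cR_{\le e}/\cR_{\le e-1}$, and this identification respects products.
\end{lemma}

The link between syzygies in $B$ and falls of degree is standard in cryptanalysis \cite{BFS03,DG10}. We need it in the following form.

\begin{lemma}\label{lem:fall}
If the top part of $F$ is semi-regular up to degree $D\ge d$, then $\cV_D(F)\cap\cR_{\le d-1}=0$.
\end{lemma}
\begin{proof}
Let $\cW_e=\{\sum_j g_jF_j : g_j\in\cR_{\le e-d}\}$, so that $\cW_{d-1}=0$. We claim that
\begin{equation}\label{eq:fall}
\cW_e\cap\cR_{\le e-1}=\cW_{e-1}\qquad\mbox{for } d\le e\le D.
\end{equation}
Suppose $\sum_j g_jF_j$ lies in the left side. By Lemma~\ref{lem:degq}, the images of the $g_j$ in $B_{e-d}$ form a syzygy. It is a sum of tuples $h(f_i\be_j-f_j\be_i)$ and $h'f_j^{q-1}\be_j$, with forms $h,h'$ of degrees $e-2d$ and $e-qd$. Subtract from $(g_1,\ldots,g_m)$ the corresponding tuples of functions $h(F_i\be_j-F_j\be_i)$ and $h'(F_j^{q-1}-1)\be_j$. This does not change $\sum_j g_jF_j$, and it moves every $g_j$ into $\cR_{\le e-d-1}$. The claim follows.

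By (\ref{eq:fall}), a function $g\in\cW_D$ of degree less than $D$ lies in $\cW_{D-1}$, so $x_ig\in\cW_D$. Hence $\cV_D(F)\subseteq\cW_D$. Applying (\ref{eq:fall}) repeatedly gives $\cW_D\cap\cR_{\le d-1}=\cW_{d-1}=0$.
\end{proof}

We also need syzygies with entries in spaces other than $B$. For a $K$-vector space $U$ with basis $y_1,\ldots,y_m$, let
$$T(U)=K[y_1,\ldots,y_m]/(y_1^q,\ldots,y_m^q),$$
where each $y_j$ is given degree $d$. Since $(\sum c_jy_j)^q=\sum c_j^qy_j^q$, this ring does not depend on the basis, and a linear map $U\to U'$ induces a ring homomorphism $T(U)\to T(U')$. We have $T(U\oplus U')=T(U)\otimes T(U')$. In particular, $T(U)$ is a free module over $T(U')$ for every subspace $U'\subseteq U$.

\begin{dfn}\label{dfn:H}
For a graded $T(U)$-module $M$, consider the maps
$$M^{\binom m2+m}\ \stackrel{\beta}{\longrightarrow}\ M^m\ \stackrel{\alpha}{\longrightarrow}\ M,$$
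where $\alpha(g_1,\ldots,g_m)=\sum_j y_jg_j$, and the columns of $\beta$ are $y_i\be_j-y_j\be_i$ for $i<j$ and $y_j^{q-1}\be_j$. The summands are graded so that both maps preserve degrees. We put $H(M)=\ker\alpha/\operatorname{im}\beta$.
\end{dfn}

Forms $f_1,\ldots,f_m$ of degree $d$ turn $B$, and every graded quotient ring of $B$, into a $T(U)$-module in which $y_j$ multiplies by $f_j$. Then $f$ is semi-regular up to degree $D$ if and only if $H(B)_{\le D}=0$. For homological descriptions of semi-regularity see \cite{D15,HMS17}.

\begin{lemma}\label{lem:H}
Up to isomorphism, $H(M)$ does not depend on the basis of $U$. Moreover:
\begin{enumerate}
\item If $M'\subseteq M$ is a graded submodule, then $\dim H(M)_e\le\dim H(M')_e+\dim H(M/M')_e$.
\item If $M=R/I$ with $R$ a free graded module, then $H(M)\cong(I\cap UR)/UI$.
\item If $H(M)_{\le D}=0$, then this remains true when $U$ is replaced by a subspace.
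\end{enumerate}
\end{lemma}
\begin{proof}
For $M=T(U)$, comparing monomials shows that $\ker\alpha=\operatorname{im}\beta$. So $\alpha$ and $\beta$ are the first maps of a free resolution of $K$, and $H(M)=\operatorname{Tor}_1^{T(U)}(M,K)$ for every $M$. This gives the independence of the basis. The first two items follow from the long exact sequence of Tor.

For the third, lift a homogeneous basis of $M/UM$ to write $M=R/I$ with $R$ free and $I\subseteq UR$. Then $H(M)\cong I/UI$. A nonzero element of $I$ of least degree is not in $UI$, so $I_{\le D}=0$. For a subspace $U'$, the module $R$ is also free over $T(U')$, and the second item applies again.
\end{proof}

Our last tool bounds the rank lost at a random point of a small field. Multiplicities have been used in a similar way to compare notions of tensor rank \cite{MZ22}.

\begin{lemma}\label{lem:rank}
Let $S(\omega)$ be a matrix whose entries are polynomials of degree at most $\Delta$ in $K[\omega_1,\ldots,\omega_N]$, and let $\rho$ be its rank over $K(\omega)$. For uniform $\ba\in\F^N$,
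$$\E[\rk S(\ba)]\ge\rho-\frac{\Delta}{q}\cdot\rho.$$
\end{lemma}
\begin{proof}
Take a nonsingular $\rho\times\rho$ submatrix. Its determinant $\delta$ has degree at most $\Delta\rho$. If $\rk S(\ba)=\rho-c$, then row operations over $K$ make $c$ rows of the submatrix vanish at $\ba$. So $\delta$ vanishes at $\ba$ with multiplicity at least $c$. By the multiplicity Schwartz--Zippel lemma \cite{DKSS13}, the multiplicities of a nonzero polynomial $\delta\in K[\omega]$ at the points of $\F^N$ add up to at most $\deg(\delta)\cdot q^{N-1}$. Hence $\E[c]\le\Delta\rho/q$.
\end{proof}

\section{Upper Bound}\label{sec:upper}

Here we show that the range of degrees in Theorem~\ref{thm:main} has the right order. The proof also illustrates, in a simpler setting, the recursion of Section~\ref{sec:hyper}.

We begin with a version of a theorem of Salizzoni \cite{S23}.

\begin{lemma}\label{lem:solve}
Let $D\ge\max(d,q)$, and suppose the ideal of $B$ generated by the top part of $F$ contains $B_D$. Then $\cV_{D+1}(F)$ contains every affine function that vanishes on all solutions of $F$.
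\end{lemma}
\begin{proof}
The ideal contains $B_{D+1}$ as well. So by Lemma~\ref{lem:degq}, every class in $\cR_{\le D+1}/\cV_{D+1}(F)$ has a representative in $\cR_{\le D-1}$. Define linear operators on this quotient by $X_i[g]=[x_ig]$ for $g\in\cR_{\le D}$. They are well defined by the definition of $\cV_{D+1}(F)$. They commute, as one sees on representatives in $\cR_{\le D-1}$. For a polynomial $h$ of degree at most $D+1$ we have $h(X)[1]=[h]$. Thus the polynomials with $h(X)[1]=0$ form an ideal that contains all $F_j$ and all $x_i^q-x_i$. An affine $g$ that vanishes on the solutions equals $g\cdot(1-\prod_j(1-F_j^{q-1}))$ as a function. Hence it lies in this ideal, and $[g]=0$.
\end{proof}

\begin{theorem}\label{thm:upper}
Fix $q$ and $d\ge2$, and let $n\le m\le n^d$. With probability at least $1-2^{-n}$ over uniform forms $f_1,\ldots,f_m$ of degree $d$, every system with top part $f$ and at most one solution has solving degree $O((n^d/m)^{1/(d-1)})$.
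\end{theorem}
\begin{proof}
By Lemma~\ref{lem:solve} it suffices to find $D=O((n^d/m)^{1/(d-1)})$ for which the ideal of $f$ contains $B_D$. If $m\le 10\cdot2^d\log_2(2q)\cdot n$, take $D=(q-1)n+1$, so that $B_D=0$. Otherwise let
$$k=\left\lceil(10\cdot2^dn^d/m)^{1/(d-1)}\right\rceil\le n,\qquad D=(d-1)k+1 .$$
Split the variables into $k$ groups of size at most $2n/k$. Every monomial of degree $D$ is divisible by a monomial of degree $d$ in the variables of one group. The number $s$ of such monomials of degree $d$ is at most $k(2n/k)^d\le m/10$.

Consider $t$ random forms together with $i$ forms whose coefficients are independent indeterminates. Working over the field generated by these indeterminates, let $\Psi(t,i)$ be the expected dimension of $B_D$ modulo the ideal of the $t+i$ forms. Then $\Psi(0,i)\le q^n$. Also $\Psi(t,s)=0$, since we may specialize $s$ forms to the monomials above, and specializing does not increase a rank.

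Now fix all the forms except the last random one, and let $W$ be $B_D$ modulo their ideal. Multiplication by the last form is a map $B_{D-d}\to W$ whose matrix is linear in the coefficients of that form and has rank at most $\dim W$. Lemma~\ref{lem:rank} with $\Delta=1$ gives
$$\Psi(t,i)\le\Psi(t-1,i+1)+\tfrac12\,\Psi(t-1,i).$$
By induction on $t$ we get $\Psi(t,i)\le q^n4^{s-i}(3/4)^t$ for $i\le s$. So the ideal of $f$ fails to contain $B_D$ with probability at most $\Psi(m,0)\le q^n\cdot0.9^m\le2^{-n}$.
\end{proof}

\section{From an Expander to One Good System}\label{sec:one}

For the rest of the paper we put
$$r=q/p,\qquad A_s=\F[x_1,\ldots,x_s]/(x_1^{r+1},\ldots,x_s^{r+1}).$$
The $r$-monomials are a basis of $A_s$. As $r+1\le q$, any $m$ forms of degree $d$ turn $A_s$ into a module as in Definition~\ref{dfn:H}. The goal of this section is the following.

\begin{lemma}\label{lem:one}
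There is an absolute constant $C$ such that for all $q$, $d\ge2$ and $m,D\ge1$ there are an integer $s$ with
$$\max(D,\log_2m)\le s\le Cd\cdot\left(D+(mD^{d-1})^{1/d}\right)$$
and $m$ forms of degree $d$ in $A_s$ for which $H(A_s)_{\le D}=0$.
\end{lemma}

The proof needs five auxiliary lemmas. Set $k=2^{30}D$ and $a=\lceil(2m/k)^{1/d}\rceil$. The first lemma is the usual existence statement for expanders. In it, $N(J)$ stands for $\bigcup_{\tau\in J}N(\tau)$.

\begin{lemma}\label{lem:expander}
There are $10$-element sets $N(1),\ldots,N(k)\subseteq[k/2]$ such that for every $J\subseteq[k]$ with $|J|\le64D$, at least $6|J|$ elements lie in $N(\tau)$ for exactly one $\tau\in J$.
\end{lemma}
\begin{proof}
Choose the sets uniformly and independently. Fix $J$ of size $j\le64D=2^{-24}k$, and reveal the $10j$ elements of its sets one by one. Each repeats an earlier one with conditional probability at most $40j/k$. So the probability that some $J$ of size $j$ has $|N(J)|<8j$ is at most $\binom kj2^{10j}(40j/k)^{2j}\le3^{-j}$. These probabilities add up to less than $1$. When $|N(J)|\ge8j$, the number of elements covered exactly once is at least $2|N(J)|-10j\ge6j$.
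\end{proof}

Next we describe one block. It is the ring $A_{10da}$, with its variables named $x_{l,i,b}$ for $l\in[10]$, $i\in[d]$ and $b\in[a]$. Let $V$ be the $\F$-vector space with basis $y_\mu$, $\mu\in[a]^d$. Define a ring homomorphism $\varphi:T(V)\to A_{10da}$ by
$$\varphi(y_\mu)=\sum_{l=1}^{10}X_{l,\mu},\qquad X_{l,\mu}=x_{l,1,\mu_1}\cdots x_{l,d,\mu_d},$$
and let $\fk$ be its kernel, a homogeneous ideal. We call a monomial of $T(V)$ \emph{short} if it is a product of at most $10$ factors $y_\mu^i$ with $i\le r$.

\begin{lemma}\label{lem:short}
No element of $\fk$ contains a short monomial.
\end{lemma}
\begin{proof}
Let $t=\prod_\mu y_\mu^{e_\mu}$ be short, so that $\sum_\mu\lceil e_\mu/r\rceil\le10$. Write $e_\mu=u_\mu r+v_\mu$ with $0\le u_\mu<p$ and $0\le v_\mu<r$. Split $y_\mu^{e_\mu}$ into $u_\mu$ factors $y_\mu^r$ and, if $v_\mu>0$, one factor $y_\mu^{v_\mu}$. List all these factors as $y_{\nu_l}^{i_l}$, $l=1,2,\ldots$. There are at most $10$ of them, and $X=\prod_lX_{l,\nu_l}^{i_l}$ is an $r$-monomial.

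For fixed $l$, the only way to write $X_{l,\nu}^i$ as a product of monomials $X_{l,\mu}$ is to take $i$ copies of $X_{l,\nu}$. So $X$ does not occur in $\varphi(t')$ for any monomial $t'\ne t$. Its coefficient in $\varphi(t)$ is
$$\prod_\mu\frac{e_\mu!}{(r!)^{u_\mu}\,v_\mu!}\equiv\prod_\mu u_\mu!\not\equiv0\pmod p,$$
by Lucas' theorem. Hence $\varphi(\kappa)\neq0$ whenever $\kappa$ contains $t$.
\end{proof}

For $P\subseteq[k/2]$, let $V^P$ be a direct sum of copies of $V$ indexed by $P$, with basis $z_{c,\mu}$, $c\in P$. We call $c$ the \emph{index} of the variable $z_{c,\mu}$. The \emph{support} $\supp(t)$ of a monomial $t$ is the set of indices of its variables. Let $\fk(P)$ be the image of $\fk$ in $T(V^P)$ under the substitution $y_\mu\mapsto\sum_{c\in P}z_{c,\mu}$.

\begin{lemma}\label{lem:full}
Let $1\le|P|\le10$. Every nonzero element of the ideal of $T(V^P)$ generated by $\fk(P)$ contains a monomial with support $P$.
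\end{lemma}
\begin{proof}
We use the Hasse derivatives $\partial_z^{(i)}z^u=\binom uiz^{u-i}$. For $i<q$ they are well defined on $T(V^P)$, by the Leibniz rule and because $\partial_z^{(j)}z^q=0$ for $0<j<q$. If $h$ involves $z$, then $\partial_z^{(i)}h\ne0$ for some $1\le i\le r$. Indeed, take an exponent $0<u<q$ of $z$ in $h$, and let $i$ be the largest power of $p$ that divides $u$.

Suppose $g\ne0$ lies in the ideal and has no monomial with support $P$. Let $P'$ be maximal under inclusion among the supports of its monomials, and pick $c_0\in P\setminus P'$. Start with the sum of the terms of $g$ with support exactly $P'$. For each $c\in P'$ in turn, apply a derivative of order between $1$ and $r$, in a variable of index $c$, that keeps the result nonzero. This is possible because at that moment every monomial still has $c$ in its support. Let $\partial$ be the composition of these derivatives. By the maximality of $P'$, every other monomial of $g$ misses an index in $P'$, and so is killed by $\partial$. Hence $\partial g$ is nonzero and involves no variable of index $c_0$.

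Put $\ell_\mu=\sum_{c\in P}z_{c,\mu}$. By the Leibniz rule, $\partial g$ is a sum of multiples of elements $(\partial'\kappa)(\ell)$. Here $\kappa\in\fk$, and $\partial'$ is a composition of at most $10$ derivatives in the variables $y_\mu$, each of order at most $r$. By Lemma~\ref{lem:short}, $\partial'\kappa$ has no constant term. So $\partial g$ lies in the ideal generated by the $\ell_\mu$. The substitution $z_{c_0,\mu}\mapsto-\sum_{c\in P\setminus\{c_0\}}z_{c,\mu}$ kills this ideal and fixes $\partial g$. Thus $\partial g=0$, a contradiction.
\end{proof}

Let $Z=V^{[k/2]}$. The next lemma eliminates the relations of one block without enlarging supports.

\begin{lemma}\label{lem:retract}
Let $\tau\in[k]$ and $P\subseteq N(\tau)$ with $|P|\ge6$. There is a degree-preserving linear map $\theta:T(Z)\to T(Z)$ such that
\begin{itemize}
\item $\theta(1)=1$, and $\theta$ commutes with multiplication by variables whose index is not in $P$;
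\item $\theta$ kills the ideal generated by $\fk(N(\tau))$;
\item if the support of a monomial $t$ meets $P$, then every monomial of $\theta(t)$ has a support of size less than $|\supp(t)|$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $Q=N(\tau)\setminus P$, and let $M$ be the quotient of $T(V^{N(\tau)})$ by the ideal generated by $\fk(N(\tau))$. Fix $c_0\in P$, and change the basis by replacing $z_{c_0,\mu}$ with $\sum_{c\in N(\tau)}z_{c,\mu}$. This shows that
$$M\cong (T(V)/\fk)\otimes T(V^{P\setminus\{c_0\}})\otimes T(V^Q),$$
so $M$ is free over $T(V^Q)$.

Setting the variables with index in $Q$ to zero turns $M$ into the quotient of $T(V^P)$ by the ideal generated by $\fk(P)$. By Lemma~\ref{lem:full}, the monomials whose support is a proper subset of $P$, among them $1$, are linearly independent in this quotient. Extend them to a basis of it consisting of monomials. By Nakayama's lemma these monomials generate $M$ over $T(V^Q)$, and by a count of dimensions they are a basis of $M$ over $T(V^Q)$.

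For $g\in T(V^{N(\tau)})$, let $\theta(g)\in T(V^Q)$ be the coefficient of $1$ when the image of $g$ in $M$ is written in this basis. Extend $\theta$ to $T(Z)$ linearly over the variables with index outside $N(\tau)$. The first two items are immediate. For the third, if $\supp(t)\cap P$ is a nonempty proper subset of $P$, then $\theta(t)=0$. If $P\subseteq\supp(t)$, then all supports in $\theta(t)$ are contained in $(\supp(t)\setminus P)\cup Q$, and $|Q|<|P|$.
\end{proof}

We must allow a few blocks to be degenerate. Fix $L\subseteq[k]$ with $|L|\le D$. Put $\fk_\tau=\fk$ for $\tau\notin L$, and for $\tau\in L$ let $\fk_\tau$ be the ideal of $T(V)$ generated by $V$. Let $I_\tau\subseteq T(Z)$ be the ideal generated by the image of $\fk_\tau$ under $y_\mu\mapsto\sum_{c\in N(\tau)}z_{c,\mu}$, and let $I_J=\sum_{\tau\in J}I_\tau$. A \emph{relation of degree $e$} is a tuple $(g_1,\ldots,g_k)$ with $g_\tau\in(I_\tau)_e$ and $\sum_\tau g_\tau=0$. It is \emph{local} if it has at most $21D$ nonzero entries.

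\begin{lemma}\label{lem:local}
Every relation of degree $e\le D$ is a sum of local relations.
\end{lemma}
\begin{proof}
We adapt the closure argument of \cite{AR01}. Let $S\subseteq[k/2]$ with $|S|\le11D$, and let $J\subseteq[k]$. For $\tau\in J$, call the elements of
$$N(\tau)\setminus\bigl(S\cup N(L)\cup N(J\setminus\{\tau\})\bigr)$$
the \emph{private} indices of $\tau$. We say that $J$ is \emph{$S$-tight} if $|J|\le42D$ and each $\tau\in J$ has at most $5$ private indices. For such a set Lemma~\ref{lem:expander} gives $6|J|\le5|J|+|S|+|N(L)|$, and so $|J|\le21D$. It follows that the union of two $S$-tight sets is $S$-tight. Hence there is a largest $S$-tight set, which we denote by $\Cl(S)$. A monomial $t$ of degree $e$ has at most $D$ indices, and we write $\Cl(t)$ for $\Cl(\supp(t))$.

Order the monomials of degree $e$ by the size of their support, breaking ties in any fixed way. The \emph{leading} monomial of an element is its largest one. We need two facts.

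\begin{enumerate}
\item \emph{If $\supp(t)\subseteq S\cup N(\Cl(S))$, then $\Cl(t)\subseteq\Cl(S)$.}

It suffices to show that $J=\Cl(S)\cup\Cl(t)$ is $S$-tight. Its size is at most $42D$, and members of $\Cl(S)$ gain no private indices in a larger set. Let $\tau\in\Cl(t)\setminus\Cl(S)$. An index that is private for $\tau$ with respect to $J$ and $S$ avoids $S\cup N(\Cl(S))$. So it is also private with respect to $\Cl(t)$ and $\supp(t)$, and there are at most $5$ such indices.

\item \emph{If $|J|\le21D$ and $t$ is the leading monomial of some $g\in(I_J)_e$, then $t$ is the leading monomial of an element of $(I_{\Cl(t)})_e$.}

We use induction on $|J|$. If $J$ is $\supp(t)$-tight, then $J\subseteq\Cl(t)$. Otherwise some $\tau\in J$ has a set $P$ of at least $6$ private indices, and in particular $\tau\notin L$. Apply the map $\theta$ of Lemma~\ref{lem:retract}. It kills $I_\tau$. For $\sigma\in J\setminus\{\tau\}$ it maps $I_\sigma$ into itself, because the generators of $I_\sigma$ use no index in $P$. It fixes every monomial whose support avoids $P$, and $t$ is one of these. It sends the other monomials of $g$ to combinations of monomials smaller than $t$. So $\theta(g)\in I_{J\setminus\{\tau\}}$ has leading monomial $t$.
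\end{enumerate}

Call $t$ \emph{reducible} if it is the leading monomial of an element of $(I_{\Cl(t)})_e$. For each reducible $t$, fix a tuple $\bb_t\in\bigoplus_\tau(I_\tau)_e$ that vanishes outside $\Cl(t)$ and whose sum $b_t$ has leading monomial $t$. We may assume that $b_t$ uses only indices in $\supp(t)\cup N(\Cl(t))$. Indeed, setting all other variables to zero preserves $t$ and the ideals $I_\tau$ with $\tau\in\Cl(t)$.

The space $\bigoplus_\tau(I_\tau)_e$ is spanned by tuples with a single nonzero entry $h\kappa$, in some position $\tau$, where $h$ is a monomial and $\kappa\in I_\tau$ uses only indices in $N(\tau)$. Take such a tuple. Put $S=\supp(h)\cup N(\tau)$, a set of size at most $11D$, and $J=\Cl(S)$. The set $\{\tau\}$ is $S$-tight, so $\tau\in J$. Thus $g=h\kappa$ lies in $I_J$ and uses only indices in $S\cup N(J)$.

Let $g\ne0$ be any element of degree $e$ with these two properties. Its leading monomial $t$ is reducible by the second fact, and $\Cl(t)\subseteq J$ by the first. Subtracting a multiple of $b_t$ therefore keeps both properties and lowers the leading monomial. We repeat this until we reach $0$. This shows that our tuple differs from a combination of the $\bb_t$ by a relation that vanishes outside $J$, and such a relation is local.

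Consequently, every relation is a sum of local relations and of a relation $\sum_t\lambda_t\bb_t$. Then $\sum_t\lambda_tb_t=0$. The $b_t$ have distinct leading monomials, so all $\lambda_t$ are zero.
\end{proof}

It remains to combine the blocks.

\begin{proof}[Proof of Lemma~\ref{lem:one}]
Let $s=10dak$. Then $s\ge D$ and $m\le ka^d\le2^s$, and the upper bound on $s$ holds with $C=20\cdot2^{30}$. The ring $A_s$ is the tensor product of $k$ blocks, so $\varphi$ makes it a module over $T(V)^{\otimes k}=T(V^k)$. Let $\pi:V^k\to Z$ be the linear map that sends $y_\mu$ in the $\tau$'th copy of $V$ to $\sum_{c\in N(\tau)}z_{c,\mu}$. Its kernel $U$ has dimension at least $ka^d/2\ge m$, and elements of $U$ act on $A_s$ as multiplication by forms of degree $d$. By the third item of Lemma~\ref{lem:H}, it is enough to prove that $H(A_s)_{\le D}=0$ over $T(U)$.

A block has a chain of graded $T(V)$-submodules that starts with $\varphi(T(V))\cong T(V)/\fk$, and in which every further quotient is one dimensional and lies in a positive degree. Taking tensor products, $A_s$ has a chain of submodules in which each quotient is, for some $L\subseteq[k]$, the module
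$$M_L=\bigotimes_{\tau=1}^k T(V)/\fk_\tau$$
with its degrees raised by at least $|L|$. Here $\fk_\tau$ is defined from $L$ as above. Quotients with $|L|>D$ contribute nothing to $H$ in degrees up to $D$. So by the first item of Lemma~\ref{lem:H}, we only need $H(M_L)_{\le D}=0$ for $|L|\le D$.

Let $W$ be a complement of the image of $\pi$ in $Z$, and extend $\pi$ by the identity on $W$ to a surjection $V^k\oplus W\to Z$. Its kernel is still $U$. Put $R=T(V^k\oplus W)$, which is free over $T(U)$. The induced map $\pi:R\to T(Z)$ is onto and has kernel $UR$. Let $\tilde I_\tau\subseteq R$ be the ideal generated by $\fk_\tau$ in the $\tau$'th copy of $T(V)$, so that $\pi(\tilde I_\tau)=I_\tau$. Write $\tilde I_J=\sum_{\tau\in J}\tilde I_\tau$ and $\tilde I=\tilde I_{[k]}$. The module $M_L$ is a direct summand of $R/\tilde I=M_L\otimes T(W)$. By the second item of Lemma~\ref{lem:H}, our task is to show that $\tilde I\cap UR=U\tilde I$ in degrees up to $D$.

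First let $|J|\le21D$. A nonzero vector of $V^k$ that vanishes outside $J$ is not in $U$. Indeed, by Lemma~\ref{lem:expander} some index lies in $N(\tau)$ for exactly one of its nonzero positions $\tau$. So the copies of $V$ indexed by $J$, the space $U$ and some further subspace form a direct sum decomposition of $V^k\oplus W$. Hence $R/\tilde I_J$ is free over $T(U)$, and
\begin{equation}\label{eq:small}
\tilde I_J\cap UR=U\tilde I_J\subseteq U\tilde I.
\end{equation}

Now let $g=\sum_\tau g_\tau\in UR$, where the $g_\tau\in\tilde I_\tau$ have degree $e\le D$. Then $(\pi(g_\tau))_\tau$ is a relation, and Lemma~\ref{lem:local} writes it as a sum of local ones. Lift each of these to a tuple in $\bigoplus_\tau\tilde I_\tau$, lifting zero entries to zero. The sum of the entries of a lifted tuple lies in $U\tilde I$ by (\ref{eq:small}). After subtracting the lifted tuples from $(g_\tau)_\tau$, the entry in position $\tau$ lies in $\tilde I_\tau\cap UR$, which is again contained in $U\tilde I$. Therefore $g\in U\tilde I$.
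\end{proof}

\section{Restriction to Hyperplanes}\label{sec:hyper}

This section shows that a single good system in $s$ variables makes almost every system in $O(s)$ variables good. Nothing about the construction of Section~\ref{sec:one} is used. The precise statement is

\begin{lemma}\label{lem:transfer}
Suppose there are $m$ forms of degree $d$ in $A_s$ with $H(A_s)_{\le D}=0$. Then $m$ uniform and independent forms of degree $d$ in $n$ variables over $\F$ are semi-regular up to degree $D$, except with probability at most
$$m\cdot5^D\cdot10^s\cdot(7/8)^n.$$
\end{lemma}

We first analyze one hyperplane. Let $A'$ be a graded quotient ring of $B\otimes K$, let $x$ be a new variable, and put $A=A'[x]/(x^{r+1})$. Consider forms of degree $d$
$$f_j=f_j'+x\cdot g_j(\omega),\qquad j=1,\ldots,m,$$
where $f_j'\in A'$ is fixed, and the coefficients of $g_j(\omega)\in A$ are polynomials of degree at most one in $\omega=(\omega_1,\ldots,\omega_N)$. Let $h'_e=\dim H(A')_e$, taken with respect to the forms $f'_j$. Let $h_e(\omega)$ be the dimension of $H(A)_e$ over the field $K(\omega)$, and let $h_e(\ba)$ be its dimension over $K$ after substituting $\omega=\ba$.

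\begin{lemma}\label{lem:step}
For uniform $\ba\in\F^N$,
$$\E[h_e(\ba)]\le h_e(\omega)+\frac rq\sum_{l=0}^rh'_{e-l}.$$
\end{lemma}
\begin{proof}
Let $\alpha$ and $\beta$ be the matrices, in degree $e$, of the maps of Definition~\ref{dfn:H} for $A$. If $c$ is the dimension of the middle space, then $h_e=c-\rk\alpha-\rk\beta$, both at $\omega$ and at $\ba$.

Decompose $A=\bigoplus_{l=0}^rx^lA'$, and call $l$ the \emph{level} of the corresponding rows and columns. Let $\gamma$ be $\alpha$ or $\beta$. It never lowers the level. In $f_j$, and hence in $f_j^{q-1}$, each factor $\omega_i$ is accompanied by a factor $x$. So an entry of $\gamma$ that raises the level by $u$ has degree at most $u$ in $\omega$. Let $\gamma_0$ be the part of $\gamma$ that preserves the level. It is the direct sum of the corresponding matrices for $A'$ in degrees $e,e-1,\ldots,e-r$. Thus
\begin{equation}\label{eq:diag}
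c-\rk\alpha_0-\rk\beta_0=\sum_{l=0}^rh'_{e-l}.
\end{equation}

After changing bases over $K$ within each level and reordering,
$$\gamma_0=\begin{pmatrix}I&0\\0&0\end{pmatrix},\qquad
\gamma=\begin{pmatrix}I+G_{11}&G_{12}\\G_{21}&G_{22}\end{pmatrix},$$
where all four matrices $G_{ij}$ strictly raise the level. In particular $G_{11}^{r+1}=0$. So, at $\omega$ and at every $\ba$, we have $\rk\gamma=\rk\gamma_0+\rk S$ for the Schur complement
$$S=G_{22}-G_{21}\Bigl(\sum_{i=0}^r(-G_{11})^i\Bigr)G_{12}.$$
The bound on the degree of an entry by its increase in level is preserved under sums and products. Hence all entries of $S$ have degree at most $r$. By Lemma~\ref{lem:rank},
$$\rk\gamma(\omega)-\E[\rk\gamma(\ba)]\le\frac rq\bigl(\rk\gamma(\omega)-\rk\gamma_0\bigr).$$
Adding these inequalities for $\alpha$ and $\beta$, and using (\ref{eq:diag}), we obtain
$$\E[h_e(\ba)]-h_e(\omega)\le\frac rq\Bigl(\sum_{l=0}^rh'_{e-l}-h_e(\omega)\Bigr).$$
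As $h_e(\omega)\ge0$, the lemma follows.
\end{proof}

Applying this to one variable after another yields Lemma~\ref{lem:transfer}.

\begin{proof}[Proof of Lemma~\ref{lem:transfer}]
Divide the coefficients of $f_1,\ldots,f_m$ into $n$ groups. Group $i$ consists of the coefficients of the monomials whose last variable is $x_i$. Let $0\le t\le n$, and let $G\subseteq\{t+1,\ldots,n\}$ with $|G|\le s$. Choose the coefficients in groups $1,\ldots,t$ at random from $\F$. Let those in the groups $i\in G$ be independent indeterminates, and let $K_G$ be the field they generate over $\F$. Define $A(t,G)$ to be the quotient of $K_G[x_1,\ldots,x_n]$ by
$$x_i^q\ \ (i\le t),\qquad x_i^{r+1}\ \ (i\in G),\qquad x_i\ \ (\mbox{all other }i).$$
The remaining coefficients multiply monomials that vanish in this ring, so $f_1,\ldots,f_m$ are well defined in it. Put
$$\Phi(t,G)=\E\Bigl[\,\sum_{e\le D}5^{-e}\dim H(A(t,G))_e\Bigr].$$
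Since $A(n,\emptyset)=B$, Markov's inequality bounds the probability of failure by $5^D\Phi(n,\emptyset)$. We establish three properties of $\Phi$.

\begin{enumerate}
\item \emph{$\Phi(0,G)\le m(5/4)^s$.}

We have $\dim H(A(0,G))_e\le m\cdot\dim A(0,G)_{e-d}$, and $\sum_e5^{-e}\dim A(0,G)_e\le(5/4)^{|G|}$.

\item \emph{If $|G|=s$, then $\Phi(t,G)=0$.}

The ring $A(0,G)$ is a copy of $A_s\otimes K_G$ in which all coefficients of the forms are independent indeterminates. They can be specialized to the system in the hypothesis, and this does not increase the ranks of $\alpha$ and $\beta$. Hence $H(A(0,G))_{\le D}=0$. Filtering by the powers of $x_t$, then of $x_{t-1}$, and so on, gives a chain of submodules of $A(t,G)$ whose quotients are copies of $A(0,G)$ with degrees raised by nonnegative amounts. By Lemma~\ref{lem:H}, $H(A(t,G))_{\le D}=0$ for every choice of the random coefficients.

\item \emph{If $t\ge1$ and $|G|<s$, then $\Phi(t,G)\le\Phi(t-1,G\cup\{t\})+\frac34\,\Phi(t-1,G)$.}

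Fix the coefficients in groups $1,\ldots,t-1$. Write $x=x_t$, $A'=A(t-1,G)$ and $h'_e=\dim H(A')_e$. These numbers do not depend on group $t$. We have $A(t,G)=A'[x]/(x^q)$, and for $l<q$ the quotient $(x^l)/(x^{l+1})$ is $A'$ with its degrees raised by $l$. So Lemma~\ref{lem:H} gives
$$\dim H(A(t,G))_e\le\dim H\bigl(A'[x]/(x^{r+1})\bigr)_e+\sum_{l>r}h'_{e-l}.$$
Apply Lemma~\ref{lem:step} with $K=K_G$, taking $\omega$ to be the coefficients of group $t$. When these are indeterminates, $A'[x]/(x^{r+1})$ becomes $A(t-1,G\cup\{t\})$. As $r/q\le1/2$, the expectation over group $t$ satisfies
$$\E[\dim H(A(t,G))_e]\le\dim H(A(t-1,G\cup\{t\}))_e+\frac12h'_e+\sum_{l\ge1}h'_{e-l}.$$
Multiply by $5^{-e}$, sum over $e\le D$, and average over the other groups. The claim follows because $\frac12+\sum_{l\ge1}5^{-l}=\frac34$.
\end{enumerate}

Since $\frac18+\frac34=\frac78$, induction on $t$ now gives
$$\Phi(t,G)\le m\cdot(5/4)^s\cdot8^{s-|G|}\cdot(7/8)^t.$$
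In particular $\Phi(n,\emptyset)\le m\cdot10^s\cdot(7/8)^n$.
\end{proof}

\section{Showing that a random system has no degree fall}\label{sec:final}

We now put Sections~\ref{sec:one} and~\ref{sec:hyper} together.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $C$ and $s$ be as in Lemma~\ref{lem:one}, and set $\epsilon=(300C)^{-2}$. Since $m\ge n$, the assumption on $D$ gives $dD\le\epsilon n$. It also gives
$$d\cdot(mD^{d-1})^{1/d}\le d^{1/d}\,\epsilon^{(d-1)/d}\,n\le2\sqrt\epsilon\cdot n.$$
Hence $s\le3C\sqrt\epsilon\cdot n=n/100$. Recall that $D\le s$ and $m\le2^s$. By Lemma~\ref{lem:transfer}, $f$ fails to be semi-regular up to degree $D$ with probability at most
$$100^s\cdot(7/8)^n\le\left(100^{1/100}\cdot7/8\right)^n\le2^{-n/10}.$$
This proves the first item, and Lemma~\ref{lem:fall} derives the second from it.
\end{proof}

A \emph{random system} consists of $m$ uniform and independent polynomials of degree at most $d$. A \emph{planted system} is a random system conditioned on vanishing at a given point.

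\begin{corollary}\label{cor:final}
Fix $q$ and $d\ge2$, and let $2n\le m\le n^d$. With probability $1-2^{-\Omega(n)}$, a random system has no solution, a planted system has exactly one, and both have solving degree
$$\Theta\left((n^d/m)^{1/(d-1)}\right).$$
If $q=2$ and $m=O(n)$, then with the same probability every polynomial calculus refutation over $\FF_2$ of a random system contains $2^{\Omega(n)}$ monomials.
\end{corollary}
\begin{proof}
A point other than the planted one is a solution with probability $q^{-m}$. So such a solution exists with probability at most $q^{n-m}\le2^{-n}$. In both models the top part is uniform, and Theorem~\ref{thm:upper} gives the upper bound. Some nonzero affine function vanishes on the set of solutions, so Theorem~\ref{thm:main} gives the lower bound. If no integer $D$ satisfies the hypothesis of that theorem, the claimed lower bound is a constant and there is nothing to prove.

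Impagliazzo, Pudl\'ak and Sgall \cite{IPS99} showed that if equations of degree $d$ in $n$ Boolean variables have a polynomial calculus refutation with $S$ monomials, then they have one of degree $O(\sqrt{n\log S}+d)$. For $m=O(n)$ the degree must be $\Omega(n)$, and so $\log S=\Omega(n)$.
\end{proof}

Some cases of Corollary~\ref{cor:final} are listed below, for fixed $q$. The last column is the number of $(q-1)$-monomials up to the solving degree, that is, the number of columns of the matrix on which XL performs Gaussian elimination.

\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|c|c|c|}
\hline
$d$ & $m$ & Solving degree & Monomials\\
\hline $2$ & $2n$ & $\Theta(n)$ & $2^{\Theta(n)}$\\
\hline $2$ & $n\log n$ & $\Theta(n/\log n)$ & $2^{\Theta(n\log\log n/\log n)}$\\
\hline $2$ & $n^{3/2}$ & $\Theta(\sqrt n)$ & $2^{\Theta(\sqrt n\log n)}$\\
\hline $2$ & $n^2/\log n$ & $\Theta(\log n)$ & $n^{\Theta(\log n)}$\\
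\hline $3$ & $2n$ & $\Theta(n)$ & $2^{\Theta(n)}$\\
\hline $3$ & $n^2$ & $\Theta(\sqrt n)$ & $2^{\Theta(\sqrt n\log n)}$\\
\hline
\end{tabular}
\end{center}

\begin{thebibliography}{99}

\bibitem{ABGH13} H. Abasi, N. H. Bshouty, A. Gabizon and E. Haramaty. On $r$-simple $k$-path. arXiv, December 2013; MFCS 2014.

\bibitem{AR01} M. Alekhnovich and A. A. Razborov. Lower bounds for polynomial calculus: non-binomial case. FOCS 2001.

\bibitem{BFS03} M. Bardet, J.-C. Faug\`ere and B. Salvy. Complexity of Gr\"obner basis computation for semi-regular overdetermined sequences over $\FF_2$ with solutions in $\FF_2$. INRIA Research Report 5049, 2003.

\bibitem{BFSY05} M. Bardet, J.-C. Faug\`ere, B. Salvy and B.-Y. Yang. Asymptotic behaviour of the degree of regularity of semi-regular polynomial systems. MEGA 2005.

\bibitem{BI99} E. Ben-Sasson and R. Impagliazzo. Random CNF's are hard for the polynomial calculus. FOCS 1999.

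\bibitem{BGP06} C. Berbain, H. Gilbert and J. Patarin. QUAD: a practical stream cipher with provable security. EUROCRYPT 2006.

\bibitem{BDL26} M. Boij, E. Dannetun and S. Lundqvist. Independence of generic forms and the Fr\"oberg conjecture. arXiv:2605.03872, 2026.

\bibitem{CEI96} M. Clegg, J. Edmonds and R. Impagliazzo. Using the Groebner basis algorithm to find proofs of unsatisfiability. STOC 1996.

\bibitem{CKPS00} N. Courtois, A. Klimov, J. Patarin and A. Shamir. Efficient algorithms for solving overdefined systems of multivariate polynomial equations. EUROCRYPT 2000.

\bibitem{D15} C. Diem. Bounded regularity. J. Algebra 423, 2015.

\bibitem{DG10} V. Dubois and N. Gama. The degree of regularity of HFE systems. ASIACRYPT 2010.

\bibitem{DKSS13} Z. Dvir, S. Kopparty, S. Saraf and M. Sudan. Extensions to the method of multiplicities, with applications to Kakeya sets and mergers. SIAM J. Comput. 42, 2013.

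\bibitem{F99} J.-C. Faug\`ere. A new efficient algorithm for computing Gr\"obner bases ($F_4$). J. Pure Appl. Algebra 139, 1999.

\bibitem{Fr85} R. Fr\"oberg. An inequality for Hilbert series of graded algebras. Math. Scand. 56, 1985.

\bibitem{HSS13} E. Haramaty, A. Shpilka and M. Sudan. Optimal testing of multivariate polynomials over small prime fields. SIAM J. Comput. 42, 2013.

\bibitem{HL87} M. Hochster and D. Laksov. The linear syzygies of generic forms. Comm. Algebra 15, 1987.

\bibitem{HMS17} T. J. Hodges, S. D. Molina and J. Schlather. On the existence of semi-regular sequences. arXiv:1412.7865, 2014.

\bibitem{IPS99} R. Impagliazzo, P. Pudl\'ak and J. Sgall. Lower bounds for the polynomial calculus and the Gr\"obner basis algorithm. Comput. Complexity 8, 1999.

\bibitem{KMOSW26} R. Kothari, T. Metger, R. O'Donnell, N. Shutty and K. Wu. Exponential quantum speedup for $\FF_3^n$-Subset-Sum? Or, rigorous classical algorithms for Binary-Error LWE. arXiv:2609.40321, 2026.

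\bibitem{MZ22} G. Moshkovitz and D. G. Zhu. Quasi-linear relation between partition and analytic rank. arXiv:2211.05780, 2022.

\bibitem{S23} F. Salizzoni. An upper bound for the solving degree in terms of the degree of regularity. arXiv:2304.13485, 2023.

\bibitem{ST21} I. Semaev and A. Tenti. Probabilistic analysis on Macaulay matrices over finite fields and complexity of constructing Gr\"obner bases. J. Algebra 565, 2021.

\end{thebibliography}

\end{document}
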